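\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathcal E}
\newcommand\G{\mathcal G}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sign{\operatorname{Sign}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Prob{\operatorname{Prob}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Twisted rho invariants and linear groups]
{Twisted rho invariants, linear groups\\ and homotopy invariance}
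\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed oriented manifold of odd dimension, with a flat hermitian bundle $\E$ and a flux form $H$. We show that the twisted rho invariant $\rho(X,\E,H)$ of Benameur and Mathai differs from the Atiyah-Patodi-Singer rho invariant by an explicit integer, which is an oriented homotopy invariant for every fundamental group. We then prove that $\rho(X,\E,H)$ is an oriented homotopy invariant if $\pi_1(X)$ is a torsion-free linear group, and also if $\pi_1(X)$ is arbitrary and the holonomy group of $\E$ is torsion-free. No assembly conjecture is assumed. For $H=0$ this establishes Weinberger's conjecture for all linear groups. For linear fundamental groups with torsion, in dimensions at least five, we determine exactly which bundles give a homotopy invariant. The main tool is a trace formula for signatures of hermitian forms over the group ring of a linear group.
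\end{abstract}

\keywords{twisted rho invariant, twisted signature complex, spectral flow, homotopy invariance, linear groups, amenable actions, Farrell-Jones conjecture}
\subjclass[2020]{Primary 58J28; Secondary 57R67, 19K56, 20H20.}

\maketitle

\section*{Introduction}

In their work on spectral asymmetry \cite{APS2, APS3}, Atiyah, Patodi and Singer attached a real number $\rho(X,\E)$ to a closed oriented manifold $X$ of dimension $2m-1$ and a flat hermitian bundle $\E$ of rank $n$. It is defined through eta invariants of the odd signature operator, but does not depend on the metric. It is not a homotopy invariant in general, since it distinguishes homotopy equivalent lens spaces. A conjecture of Weinberger (see \cite{We} and \cite[Conjecture A]{KL}) predicts that it is one when $\pi_1(X)$ is torsion-free.

Benameur and Mathai \cite{BM} twisted the odd signature operator by a closed flux form $H=\sum_{j\ge1} i^{j+1}H_{2j+1}$ and obtained an invariant $\rho(X,\E,H)$. Their Theorem 6.1 asserts its homotopy invariance when $\pi_1(X)$ is torsion-free and the maximal Baum-Connes map is bijective. This hypothesis excludes every infinite group with property (T). In this paper we determine the contribution of the flux for all groups, and we remove the assembly hypothesis for all linear groups.

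Our first result (Theorem \ref{thm:flux}) is the formula
\begin{equation}\label{eq:intro1}
\rho(X,\E,H)=\rho(X,\E)+\sigma(X,\E,H)-n\,\sigma(X,\C,H).
\end{equation}
The integer $\sigma$ is a sum of signatures of hermitian forms coming from the spectral sequence of twisted de Rham cohomology, and it is an oriented homotopy invariant. Thus the change of $\rho(X,\E,H)$ under a homotopy equivalence never depends on $H$. The proof adapts the description of the jumps of the eta invariant that Farber and Levine \cite{FL} and Kirk and Klassen \cite{KK} gave for deformations of a flat connection.

For $H=0$, homotopy invariance was proved by Neumann \cite{Ne} for free abelian groups, and by Weinberger \cite{We} for torsion-free groups satisfying the Borel conjecture. It holds for torsion-free groups satisfying the $L$-theoretic Farrell-Jones conjecture rationally, see \cite{CW, LR}. Among these are the torsion-free linear groups over global fields, by R\"uping \cite{Ru}. Keswani \cite{Ke} proved it under the maximal Baum-Connes conjecture, and other proofs were given in \cite{PS, HR}. By \eqref{eq:intro1}, all these results extend to arbitrary flux. For general groups, Weinberger showed in the appendix to \cite{FL} that the change of $\rho$ is rational, and Guentner, Higson and Weinberger \cite{GHW} bounded its denominator in terms of the torsion in the holonomy group. To our knowledge, the Farrell-Jones conjecture is open for linear groups in general, and Weinberger's conjecture was open for them as well.

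Our main result (Theorem \ref{thm:main}) is the following. Let $h\colon X'\to X$ be an oriented homotopy equivalence, and let $\pi_1(X)\to\Gamma$ be a homomorphism to a group that is linear over a field, or over any commutative ring. Then there are elements $g_1,\dots,g_s\in\Gamma$ \emph{of finite order} and constants $c_1,\dots,c_s$ such that
\begin{equation}\label{eq:intro2}
\rho(X',h^*\E_\alpha,h^*H)-\rho(X,\E_\alpha,H)=\sum_{j=1}^s c_j\,\bigl(n-\tr\alpha(g_j)\bigr)
\end{equation}
for all $n$, all $\alpha\colon\Gamma\to U(n)$ and all $H$. In particular the twisted rho invariant is a homotopy invariant when $\pi_1(X)$ is torsion-free and linear. Since holonomy groups are linear, it is also one for arbitrary $\pi_1(X)$, provided the holonomy group of $\E$ is torsion-free. For linear $\pi_1(X)$ and $\dim X\ge5$ we obtain a necessary and sufficient condition (Corollary \ref{cor:iff}).

We do not prove the Farrell-Jones conjecture for linear groups. Instead we show in the Appendix that a finitely generated linear group acts amenably on a product of compact spaces, on each of which it acts through a product of linear groups over global fields. Higson's argument for the Novikov conjecture \cite{Hi} and the continuity of $K$-theory then reduce the problem to R\"uping's theorem. The use of valuations in the Appendix is inspired by \cite{GHW}. The new point is that they can be replaced by specializations, with control that is uniform in the specialization.

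Weinberger's conjecture for arbitrary torsion-free groups is not settled here. By \eqref{eq:intro1}, it is equivalent to its twisted version.

\section{Twisted signature complexes in odd dimensions}

We fix the notation and introduce the integer $\sigma$. Only the definition of the twisted rho invariant is taken from \cite{BM}.

\subsection{Flux forms and the rho invariant}
Let $X$ be a closed, connected, oriented Riemannian manifold of dimension $2m-1$, and let $(\E,\nabla)$ be a flat hermitian bundle of rank $n$. A \emph{flux form} is a form $H=\sum_{j\ge1}i^{j+1}H_{2j+1}$, where $H_{2j+1}$ is real, closed and of degree $2j+1$. As in \cite[\S 3.1]{BM}, there is no component of degree one.

Put $\Omega=\Omega^\bullet(X,\E)$. The operator $T$ given by $i^{m+p(p+1)}\star$ on $p$-forms is a self-adjoint involution of $\Omega$ which reverses parity. The hermitian form
$$
b(\omega,\omega')=(T\omega,\omega')=i^{m+p(p+1)}\int_X\omega\wedge\overline{\omega'},\qquad \omega\in\Omega^p(X,\E),
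$$
does not depend on the Riemannian metric. Stokes' theorem and graded commutativity give, for a real $k$-form $\theta$,
\begin{equation}\label{eq:sym}
b(\nabla\omega,\omega')=b(\omega,\nabla\omega'),\qquad
b(\theta\wedge\omega,\omega')=(-1)^{k(k+1)/2}\,b(\omega,\theta\wedge\omega').
\end{equation}
Hence the differential $\nabla_H=\nabla+H\wedge\cdot\,$ is symmetric for $b$, and its $L^2$-adjoint is $T\nabla_HT$. The twisted odd signature operator of \cite{BM}, given on $2p$-forms by $i^m(-1)^p(\nabla_H\star-\star\nabla_{-\overline H})$, is
$$
D^\E_H=(\nabla_HT+T\nabla_H)\big|_{\Omega^{\rm even}}.
$$
Its square is the Laplacian of $\nabla_H$ on even forms. One sets
$$
\rho(X,\E,H)=\eta(D^\E_H)-n\,\eta(D^\C_H),
$$
where $\C$ is the trivial line bundle. Then $\rho(X,\E)=\rho(X,\E,0)$ is the invariant of \cite{APS2}.

\subsection{Signatures in the twisted spectral sequence}
Consider the family of differentials
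$$
d_t=\nabla+\sum_{j\ge1}t^j\,i^{j+1}H_{2j+1}\wedge\cdot\,,\qquad t\in\R .
$$
Each is symmetric for $b$. If $N$ denotes the degree operator, then
\begin{equation}\label{eq:scale}
t^{N/2}\,d_1\,t^{-N/2}=t^{1/2}\,d_t\qquad(t>0).
\end{equation}
We also view $d_t$ as a differential on the polynomials $\Omega[t]$. For $r\ge1$ put
$$
\mathcal Z_r=\{\omega\in\Omega[t]: d_t\omega\in t^r\Omega[t]\},\qquad
V_r=\{[\omega(0)]:\omega\in\mathcal Z_r\}\subset H^\bullet(X,\E).
$$
Thus $V_r$ is the image of the cohomology of $\Omega[t]/t^r$ in $H^\bullet(X,\E)$. For $\omega,\omega'\in\mathcal Z_r$, the coefficient of $t^r$ in $b(d_t\omega,\omega')$ is $b(\beta,\omega'(0))$, where $\beta=(t^{-r}d_t\omega)(0)$. The form $\beta$ is $\nabla$-closed because $d_t^2=0$, so this coefficient depends on $\omega'$ only through $[\omega'(0)]$. It is hermitian in $(\omega,\omega')$ because $d_t$ is symmetric. It therefore defines a hermitian form $Q_r$ on $V_r$.

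If $t$ is given degree $-2$, then $d_t$ is homogeneous of degree one. So $V_r$ is graded, and $Q_r$ pairs degree $p$ with degree $2m-2-2r-p$. In particular $Q_r=0$ for $r\ge m$, and only degree $m-1-r$ contributes to its signature.

\begin{definition}
We set $\sigma(X,\E,H)=\sum_{r=1}^{m-1}\Sign(Q_r)\in\Z$.
\end{definition}

\begin{proposition}[Homotopy invariance of $\sigma$]\label{prop:sigma}
Let $h\colon X'\to X$ be a smooth oriented homotopy equivalence, and let $H'$ be a flux form on $X'$ cohomologous to $h^*H$. Then $\sigma(X',h^*\E,H')=\sigma(X,\E,H)$.
\end{proposition}

\begin{proof}
Write $H'_{2j+1}=h^*H_{2j+1}+dB_{2j}$ with $B_{2j}$ real, and put $B_t=\sum_{j\ge1}t^ji^{j+1}B_{2j}$. By \eqref{eq:sym}, multiplication by $B_t$ is skew for $b$. Since $h$ has degree one, the map $\Phi=e^{-B_t}\wedge h^*$ preserves $b$, and it satisfies $d'_t\Phi=\Phi d_t$. Modulo $t$ it equals $h^*$, which is a quasi-isomorphism. By the five lemma, $\Phi$ is a quasi-isomorphism modulo $t^r$ for every $r$. Hence $h^*$ carries $(V_r,Q_r)$ isomorphically onto $(V'_r,Q'_r)$.
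\end{proof}

\section{Spectral flow and calculation of the twisted rho invariant}

We now compare the twisted and untwisted invariants along the path of operators $D^\E_t=(d_tT+Td_t)|_{\Omega^{\rm even}}$, $0\le t\le 1$.

\begin{theorem}\label{thm:flux}
For all $X$, $\E$ and $H$ as above,
$$
\rho(X,\E,H)=\rho(X,\E)+\sigma(X,\E,H)-n\,\sigma(X,\C,H).
$$
\end{theorem}

The whole spectral flow occurs at $t=0$, where it is computed by the following lemma, compare \cite[\S 3]{FL}.

\begin{lemma}\label{lem:jump}
Suppose that $D^\E_0$ has no nonzero eigenvalue in $[-a,a]$. For small $t>0$, the number of eigenvalues of $D^\E_t$ in $(0,a)$ minus the number in $(-a,0)$ equals $\sigma(X,\E,H)$.
\end{lemma}

\begin{proof}
The Laplacian $\Delta_t=(d_tT+Td_t)^2$ commutes with $T$ and $d_t$ and preserves parity. Let $F_t\subset\Omega$ be the sum of its eigenspaces with eigenvalue less than $a^2$. Then $F_0$ is the space of harmonic forms. Near $t=0$ the projection onto $F_t$ is real-analytic in $t$, as an operator from $L^2$ to any Sobolev space.

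The operators $Td_t$ and $d_tT$ are self-adjoint and preserve parity, and their product in either order is zero. So the signature of $D^\E_t$ on $F_t^{\rm even}$ is the sum of their signatures on that space. Conjugation by $T$ turns $d_tT$ on $F_t^{\rm even}$ into $Td_t$ on $F_t^{\rm odd}$. The number to be computed is therefore the signature of $Td_t$ on $F_t$.

By Rellich's theorem \cite[II.6]{Ka}, $F_t$ has an analytic orthonormal basis $\phi_k(t)$ with $Td_t\phi_k=\lambda_k(t)\phi_k$ and $\lambda_k$ analytic. Let $r_k\in\{1,2,\dots,\infty\}$ be the order of vanishing of $\lambda_k$ at $0$. For finite $r_k$, let $a_k$ be the leading coefficient.

If $r_k\ge r$, the Taylor polynomial of order $r$ of $\phi_k$ lies in $\mathcal Z_r$. Conversely, for $\omega\in\mathcal Z_r$ we have
$$
\lambda_k(t)\,(\omega(t),\phi_k(t))=(Td_t\omega(t),\phi_k(t))=O(t^r),
$$
so $(\omega(0),\phi_k(0))=0$ whenever $r_k<r$. Thus the classes $[\phi_k(0)]$ with $r_k\ge r$ form a basis of $V_r$. Since $b(d_t\phi_k,\phi_l)=\lambda_k(t)\delta_{kl}$, the form $Q_r$ is diagonal in this basis, with entry $a_k$ if $r_k=r$ and $0$ otherwise. Consequently $\sigma(X,\E,H)=\sum_{r_k<\infty}\sgn a_k$, which is the signature of $Td_t$ on $F_t$ for small $t>0$.
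\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flux}]
Put $\rho(t)=\eta(D^\E_t)-n\,\eta(D^\C_t)$. Fix $t_0\in[0,1]$, and choose $a>0$ such that neither $D^\E_{t_0}$ nor $D^\C_{t_0}$ has a nonzero eigenvalue in $[-a,a]$. Near $t_0$ write $\eta(D^\E_t)=\eta^\E_a(t)+s^\E_a(t)$, where $s^\E_a(t)$ is the sum of the signs of the eigenvalues in $(-a,a)$.

The function $\eta^\E_a$ is smooth. Its derivative is the integral of a density that is computed locally from $D^\E_t$ and its $t$-derivative, see \cite[\S 2]{APS3} and \cite[\S 1.13]{Gi}. Locally, $D^\E_t$ is a direct sum of $n$ copies of $D^\C_t$. So $\eta^\E_a-n\,\eta^\C_a$ is constant near $t_0$.

By \eqref{eq:scale} and Hodge theory, the kernels of $D^\E_t$ and $D^\C_t$ have constant dimension for $t>0$. If $t_0>0$, then $s^\E_a$ and $s^\C_a$ therefore vanish near $t_0$. Hence $\rho(t)$ is constant on $(0,1]$. For $t_0=0$, Lemma \ref{lem:jump} gives $\rho(t)-\rho(0)=\sigma(X,\E,H)-n\,\sigma(X,\C,H)$ for small $t>0$.
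\end{proof}

Together with Proposition \ref{prop:sigma} this gives the following, with no hypothesis on $\pi_1(X)$.

\begin{corollary}\label{cor:defect}
If $h\colon X'\to X$ is an oriented homotopy equivalence and $H'$ is a flux form cohomologous to $h^*H$, then
$$
\rho(X',h^*\E,H')-\rho(X,\E,H)=\rho(X',h^*\E)-\rho(X,\E).
$$
\end{corollary}

The correction term in Theorem \ref{thm:flux} is already nontrivial in dimension three. There only $Q_1$ on $H^0(X,\E)$ contributes, and $Q_1(s,s)=|s|^2\int_XH_3$.

\begin{corollary}
If $\dim X=3$, then $\rho(X,\E,H)=\rho(X,\E)-\bigl(n-\dim H^0(X,\E)\bigr)\sgn\int_XH_3$.
\end{corollary}

\section{Signatures of hermitian forms over group rings}

The goal of this section is the trace formula of Theorem \ref{thm:trace}. All groups are countable, all compact spaces are nonempty and metrizable, and $\rtimes$ denotes the maximal crossed product.

\subsection{Review of assembly maps}
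Put $L(\Gamma)=\bigl(L_0(\R\Gamma)\oplus L_2(\R\Gamma)\bigr)\otimes\Q$. Rationally the decorations play no role, and $L(\Gamma)$ is spanned by classes of invertible matrices $A=\pm A^*$ over $\R\Gamma$. Let $H(\Gamma)$ be the corresponding sum of rational equivariant homology groups of the classifying space for proper actions, and let $\mu\colon H(\Gamma)\to L(\Gamma)$ be the assembly map \cite{LR}.

Suppose that $\Gamma$ maps to the unitary group of a unital $C^*$-algebra $B$. Then $A$, or $iA$ in the skew case, becomes an invertible self-adjoint matrix over $B$. The difference of its positive and negative spectral projections defines a natural homomorphism
$$
\Sign_B\colon L(\Gamma)\longrightarrow K_0(B)\otimes\Q .
$$
For a representation $\alpha\colon\Gamma\to U(n)$ and $B=M_n(\C)$ we write $\Sign_\alpha\colon L(\Gamma)\to\Q$. In the skew case the sign of $i$ is chosen to agree with \cite{APS2}. For fixed $x$, the number $\Sign_\alpha(x)$ is locally constant in $\alpha$, since the matrices $\alpha(A)$ stay invertible.

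Let $\G$ be the class of exact groups that satisfy the Farrell-Jones conjecture with coefficients in additive categories. We use three known facts.

\begin{enumerate}
\item[(F1)] The class $\G$ is closed under subgroups and finite products \cite{BL, BO}. It contains $\GL_N(F)$ for every global field $F$, by \cite{Ru} and \cite{GHW}. If $\Lambda\in\G$, then $\mu\colon H(\Lambda)\to L(\Lambda)$ is bijective \cite[\S 2]{LR}, and $\Lambda$ acts amenably on some compact space \cite[\S 5.1]{BO}.

\item[(F2)] Let $\Gamma$ act amenably on a compact space $Z$. Let $\Prob Z$ be the space of probability measures on $Z$, and put $B=C(\Prob Z)\rtimes\Gamma$. Then $\Gamma$ satisfies the Novikov conjecture, and $\Sign_B\circ\mu\colon H(\Gamma)\to K_0(B)\otimes\Q$ is bijective.

\item[(F3)] The image of $\mu$ is spanned by the images, under the multiplication maps $Z_\Gamma(C)\times C\to\Gamma$, of products $\sigma^*(M)\otimes v$. Here $C\subset\Gamma$ is finite with centralizer $Z_\Gamma(C)$, $v\in L(C)$, and $\sigma^*(M)$ is the symmetric signature of a closed oriented even-dimensional manifold mapping to $BZ_\Gamma(C)$.
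\end{enumerate}

Fact (F3) is the surjectivity of L\"uck's equivariant Chern character \cite{Lu}. Fact (F2) combines two theorems. Higson \cite{Hi}, using Tu's theorem \cite{Tu}, showed that the action on $\Prob Z$ is amenable, so that $B$ is also the reduced crossed product, and that the Baum-Connes map followed by $K_0(C^*_r\Gamma)\to K_0(B)$ is bijective. Land and Nikolaus \cite[Theorem D]{LN} identified the $L$-theoretic assembly map, followed by the passage to the reduced real group $C^*$-algebra, with the real Baum-Connes map after inverting $2$. To pass to complex $K$-theory, note that $KO_0\oplus KO_2\to K_0$ is a rational isomorphism.

\begin{lemma}\label{lem:assembled}
If $x$ lies in the image of $\mu$, then there are elements $g_1,\dots,g_s\in\Gamma$ of finite order and $c_1,\dots,c_s\in\C$ such that $\Sign_\alpha(x)=\sum_jc_j\tr\alpha(g_j)$ for all finite dimensional unitary $\alpha$.
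\end{lemma}

\begin{proof}
We may take $x$ to be a generator as in (F3). Decompose the pull-back of $\alpha$ to $Z_\Gamma(C)\times C$ as $\bigoplus_\chi\beta_\chi\otimes\chi$, where $\chi$ runs over the irreducible representations of $C$. The signature theorem with flat coefficients gives $\Sign_{\beta_\chi}(M)=\dim\beta_\chi\cdot\Sign(M)$. Up to a sign independent of $\alpha$, we get
$$
\Sign_\alpha(x)=\sum_\chi\Sign_{\beta_\chi}(M)\,\Sign_\chi(v)=\Sign(M)\,\Sign_{\alpha|_C}(v).
$$
This is an additive function of $\alpha|_C$, hence a linear combination of the numbers $\tr\alpha(g)$ with $g\in C$.
\end{proof}

\subsection{Admissible groups}

\begin{definition}
A group $\Gamma$ is \emph{admissible} if there are homomorphisms $q_j\colon\Gamma\to\Lambda_j$ with $\Lambda_j\in\G$, and compact $\Lambda_j$-spaces $Z_j$, for $j\ge 1$, such that the diagonal action of $\Gamma$ on $\prod_jZ_j$ is amenable.
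\end{definition}

\begin{proposition}\label{prop:admissible}
The class of admissible groups contains $\G$. It is closed under subgroups, finite products, and extensions with amenable kernel. It contains every finitely generated subgroup of $\GL_N(R)$, for every commutative ring $R$.
\end{proposition}

\begin{proof}
The first assertion follows from (F1). Amenability of actions passes to subgroups and to finite products, and it is preserved by pulling back along a homomorphism with amenable kernel \cite[Proposition 5.1.11]{BO}. This gives the second assertion.

When $R$ is a field, the last assertion is Theorem \ref{thm:linear} of the Appendix. In general we may assume $R$ finitely generated. Its nilradical $\mathfrak n$ is then nilpotent, and $R/\mathfrak n$ embeds in a finite product of fields. The kernel of $\GL_N(R)\to\GL_N(R/\mathfrak n)$ is nilpotent, so the closure properties apply.
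\end{proof}

\subsection{The trace formula}

\begin{theorem}\label{thm:trace}
Let $\Gamma$ be finitely generated and admissible, and let $x\in L(\Gamma)$. Then there are elements $g_1,\dots,g_s\in\Gamma$ of finite order and $c_1,\dots,c_s\in\C$ such that
$$
\Sign_\alpha(x)=\sum_{j=1}^sc_j\tr\alpha(g_j)
$$
for every finite dimensional unitary representation $\alpha$ of $\Gamma$.
\end{theorem}

\begin{proof}
With $q_j$, $\Lambda_j$ and $Z_j$ as in the definition, put
$$
B=C\Bigl(\Prob\prod_{j\ge1}Z_j\Bigr)\rtimes\Gamma,\qquad
B_k=C\Bigl(\Prob\prod_{j\le k}Z_j\Bigr)\rtimes\Gamma .
$$
By (F2) there is $z\in H(\Gamma)$ such that $y=x-\mu(z)$ satisfies $\Sign_B(y)=0$. By Lemma \ref{lem:assembled}, it suffices to prove that $\Sign_\alpha(y)=0$ for all $\alpha$.

The space $\Prob\prod_{j\ge1}Z_j$ is the inverse limit of the spaces $\Prob\prod_{j\le k}Z_j$. Maximal crossed products and $K_0$ commute with direct limits. Hence $\Sign_{B_k}(y)=0$ for some $k$.

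Suppose first that the matrices $\alpha(g)$ have algebraic entries. Then $\alpha(\Gamma)$ is linear over a number field, so
$$
\Lambda=\alpha(\Gamma)\times\Lambda_1\times\dots\times\Lambda_k
$$
belongs to $\G$. Let $q=(\alpha,q_1,\dots,q_k)\colon\Gamma\to\Lambda$. Choose a compact amenable $\Lambda$-space $Z_0$. Then $Z'=Z_0\times Z_1\times\dots\times Z_k$ is also an amenable $\Lambda$-space. Put $B'=C(\Prob Z')\rtimes\Lambda$.

The projection $Z'\to\prod_{1\le j\le k}Z_j$ and the map $q$ induce a unital homomorphism $B_k\to B'$ sending $g\in\Gamma$ to $q(g)$. Therefore $\Sign_{B'}(q_*y)=0$. By (F1) and (F2), the map $\Sign_{B'}$ is injective on $L(\Lambda)$, so $q_*y=0$. Since $\alpha$ factors through $q$, we get $\Sign_\alpha(y)=0$.

Finally, $\Hom(\Gamma,U(n))$ is a real algebraic set defined over $\Q$. By the Tarski-Seidenberg principle, its points with algebraic coordinates are dense. As $\Sign_\alpha(y)$ is locally constant in $\alpha$, it vanishes identically. (This last step is Weinberger's, from the appendix to \cite{FL}.)
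\end{proof}

\section{Homotopy invariance}

Given a map $f\colon X\to B\Gamma$ and $\alpha\colon\Gamma\to U(n)$, we write $\E_\alpha$ for the associated flat bundle and $\rho_\alpha(X)=\rho(X,\E_\alpha)$. We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $h\colon X'\to X$ be an oriented homotopy equivalence of closed, connected, oriented smooth manifolds of dimension $2m-1$. Let $f\colon X\to B\Gamma$ be a map, where $\Gamma$ is linear over a commutative ring, or admissible. Then there are elements $g_1,\dots,g_s\in\Gamma$ of finite order and $c_1,\dots,c_s\in\C$ such that
$$
\rho(X',h^*\E_\alpha,H')-\rho(X,\E_\alpha,H)=\sum_{j=1}^sc_j\bigl(n-\tr\alpha(g_j)\bigr)
$$
for every $n$, every $\alpha\colon\Gamma\to U(n)$, and all flux forms $H$, $H'$ with $[H']=h^*[H]$.
\end{theorem}

The link with the previous section is the following lemma, whose idea goes back to Weinberger \cite{We}. We use the signature formula of \cite[Theorem 2.4]{APS2}: for a compact oriented even-dimensional manifold $W$ mapping to $B\Gamma$,
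\begin{equation}\label{eq:aps}
\rho_\alpha(\partial W)=n\Sign(W)-\Sign_\alpha(W).
\end{equation}

\begin{lemma}\label{lem:bordism}
Let $h$ and $f$ be as above, where $\Gamma$ is now any group satisfying the Novikov conjecture. Then there is $x\in L(\Gamma)$ such that, for all $\alpha\colon\Gamma\to U(n)$,
$$
\rho_\alpha(X')-\rho_\alpha(X)=n\Sign_1(x)-\Sign_\alpha(x),
$$
where $1$ is the trivial one-dimensional representation.
\end{lemma}

\begin{proof}
Choose closed oriented manifolds $f_j\colon M_j\to B\Gamma$ whose fundamental classes form a basis of $H_*(B\Gamma;\Q)$. They form a basis of the module $\Omega^{SO}_*(B\Gamma)\otimes\Q$ over $\Omega^{SO}_*\otimes\Q$. So for some $k\ge1$ we have a finite sum
$$
k\bigl([X',fh]-[X,f]\bigr)=\sum_j\,[M_j\times P_j,\,f_j\circ{\rm pr}]
$$
in $\Omega^{SO}_{2m-1}(B\Gamma)$, where the $P_j$ are closed oriented manifolds of dimension divisible by four.

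Apply the higher signature map, which sends $[M,u]$ to $u_*(\mathcal L(M)\cap[M])\in H_*(B\Gamma;\Q)$, with $\mathcal L$ the Hirzebruch class. The left side goes to zero by the Novikov conjecture. The right side goes to $\sum_j\Sign(P_j)\,f_{j*}(\mathcal L(M_j)\cap[M_j])$. The classes in this sum are linearly independent, as one sees from their top degree terms. Hence $\Sign(P_j)=0$ for all $j$. The product formula for the eta invariant \cite{APS3, Ne} gives $\rho_\alpha(M_j\times P_j)=\Sign(P_j)\,\rho_\alpha(M_j)=0$. If $W$ is a bordism over $B\Gamma$ realizing the relation above, then \eqref{eq:aps} yields
$$
k\bigl(\rho_\alpha(X')-\rho_\alpha(X)\bigr)=n\Sign(W)-\Sign_\alpha(W).
$$

The chain complex of $W$ with coefficients in $\R\Gamma$ is a symmetric Poincar\'e pair \cite{Ra}, and we cap off its boundary algebraically. For each copy of $X'\sqcup-X$ we use the mapping cylinder of $h$. For $M_j\times P_j$, choose a graded Lagrangian $U_j\subset H_*(P_j;\R)$, which exists because $\Sign(P_j)=0$. The map $H_*(P_j;\R)\to H_*(P_j;\R)/U_j$ is a null-cobordism of the symmetric complex of $P_j$, and we use its tensor product with the symmetric complex of $M_j$.

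For every $\alpha$, the homology of the boundary of each cap surjects onto the homology of the cap. So the caps have zero intersection form. The union of $W$ and the caps is a closed symmetric Poincar\'e complex of dimension $2m$ over $\R\Gamma$. By Novikov additivity, its class $w\in L(\Gamma)$ satisfies $\Sign_\alpha(w)=\Sign_\alpha(W)$ for all $\alpha$. Take $x=w/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replace $\Gamma$ by the image of $\pi_1(X)$. This group is finitely generated, and it is admissible by Proposition \ref{prop:admissible}. By (F2) it satisfies the Novikov conjecture. By Corollary \ref{cor:defect} and Lemma \ref{lem:bordism}, the left side of the asserted formula equals $n\Sign_1(x)-\Sign_\alpha(x)$ for a fixed $x\in L(\Gamma)$. Now apply Theorem \ref{thm:trace} to $\alpha$ and to the trivial representation.
\end{proof}

We say that $\rho(X,\E,H)$ is a \emph{homotopy invariant} if $\rho(X',h^*\E,h^*H)=\rho(X,\E,H)$ for every oriented homotopy equivalence $h\colon X'\to X$.

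\begin{corollary}\label{cor:tf}
The invariant $\rho(X,\E,H)$ is a homotopy invariant in each of the following cases:
\begin{enumerate}
\item $\pi_1(X)$ is a torsion-free linear group;
\item $\pi_1(X)$ is arbitrary and the holonomy group of $\E$ is torsion-free.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $\Gamma=\pi_1(X)$ in the first case, and with $\Gamma\subset U(n)$ the holonomy group in the second. All the $g_j$ are trivial.
\end{proof}

When there is torsion, Theorem \ref{thm:main} leads to a complete answer. The necessity of the condition below is the surgery argument of \cite{We, CW}, and it holds for every fundamental group.

\begin{corollary}\label{cor:iff}
Let $\dim X=2m-1\ge5$, let $\pi_1(X)$ be linear or admissible, and let $\alpha$ be the holonomy representation of $\E$. Then $\rho(X,\E,H)$ is a homotopy invariant if and only if every $g\in\pi_1(X)$ of finite order satisfies
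$$
\alpha(g)=1\quad\text{when $m$ is even},\qquad\qquad \tr\alpha(g)\in\R\quad\text{when $m$ is odd}.
$$
\end{corollary}

\begin{proof}
By Corollary \ref{cor:defect} we may take $H=0$. Suppose the condition holds, and put $\delta(\alpha)=\rho_\alpha(X')-\rho_\alpha(X)$. For even $m$, Theorem \ref{thm:main} gives $\delta(\alpha)=0$. For odd $m$ it gives $\delta(\bar\alpha)=\delta(\alpha)$. But complex conjugation then takes $D^\E_0$ to $-D^{\bar\E}_0$, so $\delta(\bar\alpha)=-\delta(\alpha)$, and again $\delta(\alpha)=0$.

Suppose the condition fails for $g$, and let $C=\langle g\rangle$. The virtual representation $\theta=\alpha|_C-n\cdot1$ then satisfies $\theta+(-1)^m\bar\theta\ne0$. By \cite[\S 13A]{Wa}, the functionals $\beta\mapsto\Sign_\beta(x)$, for $x\in L_{2m}(\Z C)$, rationally span all functionals $\varphi$ on the representation ring of $C$ with $\varphi(\bar\beta)=(-1)^m\varphi(\beta)$. So $\Sign_\theta(x)\ne0$ for some $x$.

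Wall's realization theorem \cite[Theorem 5.8]{Wa} provides a smooth normal cobordism $W$ from the identity of $X$ to a homotopy equivalence $X'\to X$, whose surgery obstruction is the image of $x$ in $L_{2m}(\Z\pi_1(X))$. The twisted signatures of $W$ are those of $x$. By \eqref{eq:aps}, $\delta(\alpha)=\pm\Sign_\theta(x)\ne0$.
\end{proof}

\begin{remark}
The hypothesis on the holonomy group in Corollary \ref{cor:tf} is sharp. Let $\Lambda\subset U(n)$ be finitely generated, with an element $g$ of finite order $r>1$. Map the free product of $\Z/r$ and a finitely generated free group onto $\Lambda$, sending the generator of $\Z/r$ to $g$. Realize this free product as the fundamental group of a closed oriented $7$-manifold. The second half of the preceding proof shows that the resulting rho invariant is not a homotopy invariant.
\end{remark}

\appendix
\section{Amenable actions of linear groups}

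Here we prove the result on which Proposition \ref{prop:admissible} rests.

\begin{theorem}\label{thm:linear}
Every finitely generated linear group over a field is admissible.
\end{theorem}

By a \emph{nonnegative kernel} on a set we mean a function $\kappa(\gamma,\gamma')=\langle\xi_\gamma,\xi_{\gamma'}\rangle$, where the $\xi_\gamma$ are unit vectors with nonnegative coordinates in some space $\ell^2(I)$. Pull-backs and products of nonnegative kernels are nonnegative kernels. A group $\Lambda$ is exact if and only if, for every finite $S\subset\Lambda$ and $\epsilon>0$, it has a nonnegative kernel such that $\kappa(\gamma,\gamma s)\ge1-\epsilon$ for $s\in S$, and $\kappa(\gamma,\gamma g)=0$ for all $\gamma$ when $g$ is outside some finite set \cite[\S 5.1]{BO}.

Over a local field we need such kernels with linear control. Let $F$ be $\C$ or a non-archimedean local field. For $g\in\GL_N(F)$ put $\ell(g)=\log\max(1,|a|)$, the maximum being taken over the entries $a$ of $g$ and $g^{-1}$.

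\begin{lemma}\label{lem:nagata}
For every $\epsilon>0$ there is $c=c(F,N,\epsilon)$ with the following property. For every $L\ge1$ there is a nonnegative kernel $\kappa$ on $\GL_N(F)$ such that $\kappa(\gamma,\gamma g)\ge1-\epsilon$ if $\ell(g)\le L$, and $\kappa(\gamma,\gamma g)=0$ if $\ell(g)>cL$.
\end{lemma}

\begin{proof}
Let $Y$ be the symmetric space or the extended Bruhat-Tits building of $\GL_N(F)$, with base point $o$. By the Cartan decomposition, $C^{-1}\ell(g)-C\le d(o,go)\le C\ell(g)+C$ for some constant $C$.

Lang and Schlichenmaier \cite[\S\S 2--3]{LS} proved that homogeneous Hadamard manifolds, Euclidean buildings and their finite products have finite Nagata dimension. Thus there are constants $D$ and $c_0$ such that, for every $s>0$, the space $Y$ has a cover $\mathcal U$ by sets of diameter at most $c_0s$, with each set of diameter at most $s$ meeting at most $D$ members of $\mathcal U$.

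For $y\in Y$ and $U\in\mathcal U$ put $\psi_y(U)=\max(0,1-2d(y,U)/s)$. At most $D$ coordinates of $\psi_y$ are nonzero, and one of them equals $1$. So the vectors $\xi_y=\psi_y/\|\psi_y\|$ satisfy
$$
\|\xi_y-\xi_{y'}\|\le4\sqrt{2D}\;d(y,y')/s ,
$$
and they are orthogonal when $d(y,y')>(c_0+1)s$. Take $\kappa(\gamma,\gamma')=\langle\xi_{\gamma o},\xi_{\gamma'o}\rangle$ with $s=C'L$, where $C'$ is large in terms of $C$, $D$ and $\epsilon$.
\end{proof}

The next lemma allows us to truncate a kernel across a gap in its support. We write $|g|$ for word length.

\begin{lemma}\label{lem:gap}
Let $\kappa$ be a nonnegative kernel on a finitely generated group and let $r\ge 0$. Suppose that $\kappa(\gamma,\gamma g)=0$ for all $\gamma$ whenever $r<|g|\le2r$. Then the kernel $\kappa'(\gamma,\gamma g)$, equal to $\kappa(\gamma,\gamma g)$ for $|g|\le r$ and to $0$ otherwise, is a nonnegative kernel.
\end{lemma}

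\begin{proof}
Write $\kappa(\gamma,\gamma')=\sum_{u\in I}\xi_\gamma(u)\xi_{\gamma'}(u)$. Fix $u$. Any two elements of the set $\{\gamma:\xi_\gamma(u)>0\}$ have $\kappa(\gamma,\gamma')>0$. By the hypothesis, the relation $|\gamma^{-1}\gamma'|\le r$ is therefore transitive on this set, so it is an equivalence relation. Let $I'$ be the set of pairs $(u,O)$, where $O$ is one of its equivalence classes. Put $\xi'_\gamma(u,O)=\xi_\gamma(u)$ if $\gamma\in O$, and $0$ otherwise. These are unit vectors in $\ell^2(I')$, and $\kappa'(\gamma,\gamma')=\langle\xi'_\gamma,\xi'_{\gamma'}\rangle$.
\end{proof}

\begin{proposition}\label{prop:kernel}
Let $\Gamma$ be a finitely generated linear group over a field, let $S\subset\Gamma$ be finite, and let $\epsilon>0$. Then there are a surjection $q\colon\Gamma\to\Lambda$ with $\Lambda\in\G$ and a nonnegative kernel $\kappa$ on $\Gamma$ such that:
\begin{enumerate}
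\item $\kappa(\gamma,\gamma s)\ge1-\epsilon$ for all $\gamma\in\Gamma$ and $s\in S$;
\item the function $\gamma\mapsto\kappa(\gamma,\gamma g)$ is zero for all but finitely many $g$;
\item for every $g$, this function factors through $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: pole orders.} We may assume that the field is finitely generated, hence finite over $k(t_1,\dots,t_d)$, where $k$ is the prime field. Restricting scalars, we get $\Gamma\subset\GL_N(k(t_1,\dots,t_d))$. Write $t_j=u_j/u_0$. The entries of a finite symmetric generating set have a common homogeneous denominator $P\in k[u]=k[u_0,\dots,u_d]$. So $\Gamma\subset\GL_N(R)$, where $R$ is the degree zero part of $k[u][1/P]$.

Let $P_1,\dots,P_l$ be the irreducible factors of $P$, with valuations $v_1,\dots,v_l$. Put $\lambda_i(g)=\max(0,-v_i(a))$, the maximum being taken over the nonzero entries $a$ of $g$ and $g^{-1}$. For an integer $e\ge0$ let
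$$
\Gamma_e=\{g\in\Gamma:\lambda_i(g)\le e\text{ for all }i\}.
$$
The entries of elements of $\Gamma_e$ lie in the finite dimensional $k$-vector space $R_e$ of fractions $a/P^e$ with $a$ homogeneous of degree $e\deg P$.

If $w$ is a point with coordinates in a global field $F\supset k$ and $P(w)\ne0$, evaluation at $w$ gives a homomorphism $\Gamma\to\GL_N(F)$. We call it a \emph{specialization}. By (F1), the image of $\Gamma$ under a finite product of specializations lies in $\G$.

\emph{Step 2: specializations that detect the pole orders.} Fix $i$. The domain $k[u]/(P_i)$ embeds in a local field $F_i$. One can take $\C$ in characteristic zero, and a finite extension of $\F_p((\tau))$ in characteristic $p$, since these fields have infinite transcendence degree over $k$. The embedding gives a point $w\in F_i^{d+1}$ at which a polynomial in $k[u]$ vanishes exactly when it is divisible by $P_i$.

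The field $F_i$ has a dense global subfield. Choose points $w_\nu\to w$ with coordinates in that subfield and with $P(w_\nu)\ne0$. Let $q_{i,\nu}$ be the corresponding specializations, and put $T_{i,\nu}=-\log|P_i(w_\nu)|$, which tends to $\infty$. A nonzero $a\in R$ is the product of $P_i^{v_i(a)}$ and a quotient of polynomials that do not vanish at $w$. So $\log|a(w_\nu)|=-v_i(a)T_{i,\nu}+O(1)$, and therefore
\begin{equation}\label{eq:limit}
\lim_{\nu\to\infty}\ \ell(q_{i,\nu}(g))/T_{i,\nu}=\lambda_i(g)\qquad\text{for every }g\in\Gamma .
\end{equation}

\emph{Step 3: kernels that bound the pole orders.} Put $\epsilon'=\epsilon/(l+1)$. Choose $L\ge 1$ larger than all $\lambda_i(s)$ with $s\in S$. Then choose an integer $e$ larger than all the numbers $c(F_i,N,\epsilon')L$ of Lemma \ref{lem:nagata}. It is essential that $e$ does not depend on $\nu$.

Let $\kappa_{i,\nu}$ be the pull-back under $q_{i,\nu}$ of the kernel of Lemma \ref{lem:nagata} at scale $LT_{i,\nu}$. By \eqref{eq:limit}:
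\begin{enumerate}
\item[(a)] for large $\nu$, we have $\kappa_{i,\nu}(\gamma,\gamma s)\ge1-\epsilon'$ for all $\gamma$, $i$ and $s\in S$;
\item[(b)] for each $g\notin\Gamma_e$ and all $\nu$ large in terms of $g$, we have $\prod_i\kappa_{i,\nu}(\gamma,\gamma g)=0$ for all $\gamma$.
\end{enumerate}

\emph{Step 4: a kernel that cuts $\Gamma_e$ down to a finite set.} Let $F_0$ be $\Q$ or $\F_p(\tau)$, according to the characteristic. As $F_0$ is infinite, no nonzero element of $R$ vanishes at all points of $F_0^{d+1}$ where $P\ne0$. So finitely many evaluations are jointly injective on the finite dimensional space $R_e$. Let $q_0$ be the product of the corresponding specializations. It is injective on $\Gamma_e$.

The group $q_0(\Gamma)$ is exact. Hence there are a nonnegative kernel $\kappa_0$ pulled back under $q_0$ and a finite set $E\subset q_0(\Gamma)$ such that $\kappa_0(\gamma,\gamma s)\ge1-\epsilon'$ for $s\in S$, and $\kappa_0(\gamma,\gamma g)=0$ unless $q_0(g)\in E$. The set $\Gamma_e\cap q_0^{-1}(E)$ is finite. Choose $r$ such that this set and $S$ lie in the word ball of radius $r$.

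\emph{Step 5: truncation.} Now choose $\nu$ so large that (a) holds, and that (b) holds for the finitely many $g\notin\Gamma_e$ with $|g|\le2r$. Put $\tilde\kappa=\kappa_0\prod_i\kappa_{i,\nu}$. If $|g|\le2r$ and $\tilde\kappa(\gamma,\gamma g)\ne0$, then $g\in\Gamma_e\cap q_0^{-1}(E)$, so $|g|\le r$. By Lemma \ref{lem:gap}, the truncation $\kappa$ of $\tilde\kappa$ at radius $r$ is a nonnegative kernel.

Property (1) holds because $(1-\epsilon')^{l+1}\ge1-\epsilon$, and (2) is clear. Property (3) holds for $q=(q_0,q_{1,\nu},\dots,q_{l,\nu})$, viewed as a map onto its image, because the truncation involves only $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Apply Proposition \ref{prop:kernel} to the word ball of radius $j$ with $\epsilon=1/j$, obtaining $q_j\colon\Gamma\to\Lambda_j$ and $\kappa_j$. For $g\in\Gamma$, regard the function $\gamma\mapsto\kappa_j(\gamma,\gamma g)$ as an element $\varphi_j(g)$ of $\ell^\infty(\Lambda_j)$. Let $\Lambda_j$ act on $\ell^\infty(\Lambda_j)$ by right translation. Let $C(Z_j)$ be the smallest invariant unital $C^*$-subalgebra containing all the $\varphi_j(g)$. It is separable, so $Z_j$ is a compact metrizable $\Lambda_j$-space.

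The function $\varphi_j\colon\Gamma\to C(Z_j)$ is finitely supported. It is of positive type, because for $g_1,\dots,g_p\in\Gamma$ the value of the matrix $\bigl[g_a\cdot\varphi_j(g_a^{-1}g_b)\bigr]$ at $q_j(\gamma)$ is the positive semidefinite matrix $[\kappa_j(\gamma g_a,\gamma g_b)]$. Moreover $\|\varphi_j(g)-1\|\le1/j$ for $|g|\le j$.

Pull the $\varphi_j$ back to $Z=\prod_jZ_j$. We obtain finitely supported functions of positive type $\Gamma\to C(Z)$ whose values at each $g$ converge to $1$ in norm. By \cite[Theorem 4.4.3]{BO}, the action of $\Gamma$ on $Z$ is amenable.
\end{proof}

\end{document}
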